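\documentclass[lettersize,journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{booktabs,tabularx,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{A Faster Quantum Algorithm for Optimal Electric Vehicle Charging Station Placement on Arbitrary Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Intercity travel by electric vehicle depends on well-placed charging stations. The Charging Station Location Problem (CSLP) asks for the fewest stations that support a given set of trips. With $n$ candidate sites, Grover Adaptive Search solves it in about $2^{n/2}$ steps. For polynomially many trips, known techniques lower the exponent by $\Omega(n/\log n)$. This paper gives a quantum algorithm with running time $O(2^{n/2-n/(\log n)^{3/4+\varepsilon}})$ for every fixed $\varepsilon>0$, with no restriction on the network, the routes, or the driving range. The main tool is a new switching lemma. It shows that, on a random block of sites, the constraints are almost always a short signed sum of formulas with narrow clauses. Such formulas can be handled by the subexponential counting algorithm announced in October 2026. The method applies to every CNF formula of polynomial size, and it also gives a classical algorithm for satisfiability and model counting with expected time $O(2^{n-n/(\log n)^{3/4+\varepsilon}})$.
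\end{abstract}

\begin{IEEEkeywords}
Electric Vehicle, Charging Station Location, Quantum Optimization, Satisfiability, Switching Lemma.
\end{IEEEkeywords}

\section{Introduction}

An electric vehicle (EV) can make a trip longer than its range only if chargers are available along the way. Fast chargers are expensive, so a planner wants to support all intercity trips with as few stations as possible. This is the charging station location problem (CSLP). It is NP-hard, and the known exact methods take exponential time on general instances.

Radvand, Talebpour, and Khosravian~\cite{radvand} solved the CSLP on $n$ candidate sites by Grover Adaptive Search (GAS), with $O(2^{n/2})$ calls to a feasibility circuit. They round this bound to $1.4^n$. Their circuit tests one combination of stations per call. If one inexpensive call could instead settle all $2^s$ combinations on a block of $s$ sites, the exponent would drop to about $(n-s)/2$. The question is how large $s$ can be. For polynomially many trips, existing techniques remove $\Omega(n/\log n)$ from the exponent.

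This study reaches blocks of size $n/(\log n)^{3/4+\varepsilon}$ and obtains the running time
\begin{equation}
O\bigl(2^{\,n/2-n/(\log n)^{3/4+\varepsilon}}\bigr)
\label{eq:headline}
\end{equation}
for every fixed $\varepsilon>0$. It develops two subroutines. The first rewrites the constraints on a block as a signed sum of formulas with narrow clauses. The second evaluates this sum under a bound on the number of stations. The central result is that, except with probability exponentially small in $s$, the sum has only $2^{o(s)}$ nonzero terms. That result is proved here from first principles. The individual terms are evaluated by an algorithm from the 2026 preprint literature, stated as Fact~\ref{fact:count}.

The improvement is superpolynomial, but it does not change the leading term $n/2$. Lowering that term for all instances would refute the quantum strong exponential-time hypothesis for formulas of unbounded width. The method applies to arbitrary formulas in conjunctive normal form (CNF). It appears to be the first to remove $\omega(n/\log n)$ from the exponent for satisfiability of CNF formulas of arbitrary polynomial size.

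The \textbf{Literature Review} section identifies the bounds to be improved. The \textbf{Problem Statement} section fixes the model, and the \textbf{Complexity Analysis} section relates it to Hitting Set. The \textbf{Background on Grover-Based Optimization and Counting} section states the imported results. The \textbf{Quantum Circuit Design} section presents the algorithm, and the \textbf{Analysis and Results} section proves its running time. The \textbf{Conclusion and Future Work} section discusses limitations.

\section{Literature Review}

Hodgson~\cite{hodgson} modeled demand for facilities as flow along paths. Kuby and Lim~\cite{kuby} added a limited driving range, so that one trip may need several stations. Jansen~\cite{jansen} solved the related problem of hitting prescribed paths in time $2^{5\kappa}$ times a polynomial, where $\kappa$ is the cyclomatic number of the network. This helps when the network is close to a tree.

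Rao and Sodhi~\cite{rao} and Chandra et al.~\cite{chandra} applied quantum heuristics to charger placement, without optimality guarantees. Radvand et al.~\cite{radvand} gave an exact method based on the minimum-finding procedure of D\"urr and H\o yer~\cite{durr}. Their model is the one studied here.

Stronger bounds follow from work on satisfiability, because the CSLP asks for a minimum-weight solution of a CNF formula. Let the formula have $m$ clauses. Schuler~\cite{schuler} and Calabro et al.~\cite{cip} showed how to reduce the clause width to $k=O(\log(m/n))$. Fomin et al.~\cite{fomin} find a minimum-weight solution at width $k$ in about $(2-1/k)^n$ steps, and Senge~\cite{senge} gives the quantum version with the square root of this cost. Together these solve the CSLP in time $2^{n/2-\Omega(n/\log(m/n))}$. For classical satisfiability and counting, random restrictions~\cite{imp} and the polynomial method~\cite{awy,chanwilliams} reach the same order of saving, $n/\log(m/n)$.

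In October 2026, preprints by OpenAI~\cite{openai} and Anthropic~\cite{anthropic} gave $2^{o(n)}$-time algorithms for counting the solutions of formulas of fixed width. Gaspers~\cite{gaspers} gave a short proof and a generalization, and Kundu et al.~\cite{kundu} derived consequences for hitting sets of bounded size. Chen, Mao, and Zhang~\cite{cmz} compare the available bounds as the width grows. Counting remains subexponential at width $\lceil(\log n)^{1/4}\rceil$, and at any width when $m=O(n)$. At width $\sqrt{\log n}$ and arbitrary density, those bounds give no fixed saving. They therefore do not cover general CSLP instances, whose width after reduction is of order $\log n$.

The present construction borrows several ideas. H\aa stad's switching lemma~\cite{hastad} simplifies a width-$k$ formula when a fraction of about $1/k$ of the variables is left free. Impagliazzo et al.~\cite{imp} turned such lemmas into satisfiability algorithms, and theirs is the closest earlier method. The proof by encoding follows the style of Razborov~\cite{razborov}. Counting solutions by inclusion--exclusion goes back to Iwama~\cite{iwama}, and pruning the terms by an ordering resembles Lyubeznik's resolution~\cite{lyubeznik}. The treatment of rare expensive blocks is a two-level case of Ambainis's variable-time search~\cite{ambainis}.

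What is new is the expansion in rounds of Section~\ref{sec:expand} and its analysis in Lemmas~\ref{lem:few} and~\ref{lem:rare}. They allow a fraction of nearly $w/k$ of the variables to stay free, where $w$ is the width that the counting algorithm can handle. Table~\ref{tab:compare} summarizes the effect.

\begin{table}[h]
\centering
\caption{Exponent of the quantum running time for $n$ sites and polynomially many trips}
\label{tab:compare}
\begin{tabular}{ll}
\toprule
Method & Base-two exponent\\
\midrule
GAS~\cite{radvand} & $n/2+O(\log n)$\\
Combination of \cite{schuler,fomin,senge} & $n/2-\Omega(n/\log n)$\\
This paper & $n/2-n/(\log n)^{3/4+\varepsilon}$\\
\bottomrule
\end{tabular}
\end{table}

\section{Problem Statement}

Following~\cite{radvand}, an instance consists of a network $G=(\mathcal N,E)$ with edge lengths, a driving range $R$, and a set $\mathcal Q$ of paths, called trips. Let $n=|\mathcal N|$, and let $\mathcal N_q$ be the node set of trip $q$. Auxiliary nodes $O$ and $D$ are attached to the start and the end of every trip at distance zero.

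A vehicle leaves with half a charge and must arrive with half a charge. Accordingly, the accessible set $A_i^q$ contains the nodes that follow $i$ on $q$ at distance below $R$. The limit is $R/2$ for a step that leaves $O$ or enters $D$. With $x_i=1$ denoting a station at node $i$, the problem is
\begin{subequations}
\begin{align}
\min\quad&\sum_{i\in\mathcal N}x_i\\
\text{s.t.}\quad&(1-x_i)+\sum_{j\in A_i^q}x_j\ge1\notag\\
&\qquad\forall q\in\mathcal Q,\ \forall i\in\mathcal N_q\cup\{O\},\label{eq:clause}\\
&x_O=x_D=1,\quad x_i\in\{0,1\}\ \ \forall i\in\mathcal N.
\end{align}
\end{subequations}

Each constraint~\eqref{eq:clause} is a clause. After substituting $x_O$ and $x_D$, the valid combinations are the solutions of a CNF formula with $n$ variables and $m\le(n+1)|\mathcal Q|$ clauses. Only this fact is used by the algorithm.

The \emph{weight} of an assignment is its number of ones. The \emph{width} of a formula is its largest number of literals in a clause. Tautological clauses and repeated literals are removed. Clauses and formulas are viewed as $0/1$-valued functions, and logarithms are binary. Appendix~\ref{app:notation} lists the notation.

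\section{Complexity Analysis}

This section shows that the CSLP contains Hitting Set with only one additional node.

\begin{theorem}
\label{thm:hard}
Given $m\ge1$ nonempty subsets of an $n$-element set, one can build in polynomial time a CSLP instance with $n+1$ nodes and $m$ trips whose optimum is one more than the size of a smallest hitting set.
\end{theorem}

\begin{proof}
Join every two elements by an edge of length $1$. Join a new node $u$ to every element by an edge of length $2n+1$, and let $R=4n$. For each given set, create a trip that visits its elements and then ends at $u$.

On this trip, the accessible set of $O$ is exactly the given set. From each element, $u$ is accessible, since it lies at distance at most $3n$. The node $D$ is not, since it lies at distance above $R/2$. From $u$, the node $D$ is accessible.

A valid combination must therefore meet every set. It must also contain $u$, by the constraint for the last chosen element of any trip. Conversely, a hitting set together with $u$ satisfies all constraints.
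\end{proof}

Suppose that, for some fixed $\delta>0$, all CSLP instances with polynomially many trips could be solved in quantum time $O(2^{(1-\delta)n/2})$. By Theorem~\ref{thm:hard} and the known reduction to Hitting Set~\cite{cygan,qseth}, CNF formulas of polynomial size could then be solved with a base below $\sqrt2$. This would refute the Basic-QSETH hypothesis of Buhrman et al.~\cite{bps}. That hypothesis allows unbounded width, and the 2026 algorithms are not known to refute it.

\section{Background on Grover-Based Optimization and Counting}

\subsection{Amplitude Amplification}

\begin{fact}[Brassard et al.~\cite{bhmt}]
\label{fact:aa}
Let a measurement-free circuit $\mathcal A$ produce a marked outcome with probability $\sin^2\theta$, where $0<\theta\le\pi/2$.
\begin{enumerate}
\item After $g$ Grover iterations, every marked amplitude has been multiplied by $\sin((2g+1)\theta)/\sin\theta$.
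\item Given $0<\alpha\le\sin^2\theta$, a marked outcome is found with probability at least $2/3$ using $O(\alpha^{-1/2})$ applications of $\mathcal A$, its inverse, and the marking circuit.
\end{enumerate}
\end{fact}

Every search below stops after this number of applications, whether or not the promised bound $\alpha$ holds. A deterministic computation with time bound $T$ can be used as a marking circuit with $T^{O(1)}$ reversible gates~\cite{bennett}. No quantum random-access memory is needed.

\subsection{Counting Solutions of Narrow Formulas}

\begin{fact}[\cite{anthropic,cmz}]
\label{fact:count}
Fix $\gamma<1/4$. The solutions of a CNF formula with $\nu$ variables and width $w=O((\log\nu)^\gamma)$ can be counted deterministically in time $2^{o(\nu)}$ times a polynomial in the length of the formula.
\end{fact}

The explicit bound of~\cite{anthropic}, as stated in~\cite[Sec.~3]{majdoddin}, is $2^{O(w^2\nu\log\log\nu/\sqrt{\log\nu})}$. Growing widths are treated in~\cite{cmz}.

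Fact~\ref{fact:count} also counts the solutions of weight at most a given $\tau$. A tree of binary adders tests the weight with $O(\nu)$ gates. Giving each gate its own variable adds $O(\nu)$ variables and clauses of width three, and each solution of weight at most $\tau$ extends in exactly one way. This encoding is standard; see, for example,~\cite{cjz}.

\section{Quantum Circuit Design}

Fix constants $0<\varepsilon<1/4$ and $c\ge1$. The input is a formula with $n$ variables and $m$ clauses, where
\begin{equation}
m\le n2^{\Delta},\qquad(\log n)^{1/4}\le\Delta\le(\log n)^c.
\label{eq:delta}
\end{equation}
Polynomially many trips correspond to $\Delta=O(\log n)$. Throughout, $n$ is large in terms of $\varepsilon$ and $c$; smaller instances are solved by enumeration.

Put $\eta=\varepsilon/10$ and
\[
h=\lceil\eta\log\log n\rceil,\quad K=2^h,\quad w=2\lceil(\log n)^{1/4-\eta}\rceil .
\]
Let $p$ be the least positive integer with $wK^p\ge8\Delta$, and define
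\begin{gather*}
k=wK^p,\qquad r=ph,\qquad s=\lfloor n/(2K^{p+6})\rfloor,\\
\beta=2(4p)^p/h,\qquad M=(8er/\beta)^{\beta s}.
\end{gather*}
Since $w<8\Delta$, we have $8\Delta\le k<8K\Delta$. Thus $p$ is bounded by a constant, while $h\to\infty$. For large $n$ this gives
\begin{equation}
w\ge6,\qquad K\ge2^{15}pr^3,\qquad\beta\le1,
\label{eq:large}
\end{equation}
and $\log M=O(s\log h/h)=o(s)$. Also $s=o(n)$, and
\begin{equation}
s\ge\frac{nw}{16\Delta K^7}-1=\Omega\Bigl(\frac{n(\log n)^{1/4-8\eta}}{\Delta}\Bigr).
\label{eq:s}
\end{equation}
In particular, $\log s\sim\log n$, and every polynomial in $m+n$ is $2^{o(s)}$.

\subsection{Shortening the Constraints}
\label{sec:short}

The first step is Schuler's branching~\cite{schuler}. While some clause has more than $k$ literals, take the first such clause and its first $k$ literals. In the \emph{left} branch, replace the clause by the disjunction of these literals. In the \emph{right} branch, set all $k$ literals to false and simplify. The two branches partition the solutions.

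A leaf reached with $i$ right branches is a formula of width at most $k$ on the $n-ik$ unfixed variables. The following standard estimate~\cite{cip} is proved in Appendix~\ref{app:leaves}.

\begin{lemma}
\label{lem:leaves}
At most $2^{ik/4+o(s)}$ leaves have exactly $i$ right branches, uniformly in $i$.
\end{lemma}

Leaves with fewer than $n/2$ variables will be searched directly. From now on,
\[
F=C_1\wedge\dots\wedge C_m
\]
denotes a leaf with $N\ge n/2$ variables, and $m$ denotes its own number of clauses. Thus $s/N\le K^{-p-6}$. Let $V_j$ be the variable set of $C_j$.

\subsection{Identifying Valid Combinations}
\label{sec:expand}

Choose a \emph{block} $B$ of $s$ variables. An assignment $\rho$ to the other $N-s$ variables determines a \emph{cube} $\Omega_\rho$ of $2^s$ full assignments. The aim is to count the solutions in a cube.

Clauses with many variables in $B$ are removed by the identity $C_j=1-(1-C_j)$. In the first summand the clause disappears. In the second it must be false, which fixes its variables and shortens other clauses.

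The removal takes $r$ rounds, with thresholds
\[
t_a=k/2^a\qquad(0\le a\le r),
\]
so that $t_0=k$ and $t_r=w$. Initially every clause is \emph{active}, and the set of \emph{free} variables is $U=B$. Round $a=1,\dots,r$ visits the clauses in the order $j=m,m-1,\dots,1$. Call this visit \emph{slot} $(a,j)$. If $C_j$ is active and $|V_j\cap U|>t_a$, then $C_j$ is \emph{retired}, meaning that it ceases to be active. This happens in one of two ways:
\begin{itemize}
\item It is \emph{dropped}, and $U$ is unchanged.
\item It is \emph{selected}, and the variables of $Y_j=V_j\cap U$ are \emph{frozen}, that is, removed from $U$.
\end{itemize}
Otherwise nothing happens at the slot.

A \emph{run} $\pi$ is a complete sequence of these choices. The set of runs depends on $B$ but not on $\rho$. Let $W(\pi)$ be the set of frozen variables and $|\pi|$ the number of selected clauses. A clause \emph{survives} if it is never retired. Define
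\[
T_\pi(z)=\prod_{j\text{ selected}}(1-C_j(z))\prod_{j\text{ survives}}C_j(z).
\]
An assignment $z$ with $T_\pi(z)=1$ is a \emph{witness} of $\pi$.

The \emph{root} is the run that selects nothing. The \emph{parent} of any other run agrees with it before its last selection and always drops from that slot onward. This makes the runs a tree in which each run has at most $m$ children.

\begin{lemma}
\label{lem:expand}
The runs have the following properties.
\begin{enumerate}
\item $F(z)=\sum_\pi(-1)^{|\pi|}T_\pi(z)$ for every $z$.
\item On a cube, $T_\pi$ is either zero or the conjunction of an assignment to $W(\pi)$ with a formula of width at most $w$ on $B\setminus W(\pi)$.
\item A witness of a run is a witness of its parent.
\end{enumerate}
\end{lemma}

\begin{proof}
For 1), start from $F=\prod_jC_j$ and apply $C_j=1-(1-C_j)$ at each retirement.

For 2), a witness falsifies every selected clause. Either these requirements conflict with each other or with $\rho$, or they hold for exactly one assignment to $W(\pi)$. A surviving clause $C_j$ had at most $t_r=w$ free variables at slot $(r,j)$. It therefore has at most $w$ variables in $B\setminus W(\pi)$.

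For 3), every clause selected by the parent is selected by the run. At every slot, the free set of the parent contains that of the run. Hence every clause retired in the run is retired in the parent. So every factor of the parent's term is a factor of $T_\pi$.
\end{proof}

As an illustration, the four-node corridor of~\cite{radvand} has the formula
\[
(x_1\vee x_2)(\neg x_1\vee x_2)(\neg x_2\vee x_3\vee x_4).
\]
Take all four variables as the block, with one round of threshold $2$. Only the last clause is retired. Dropping it leaves $8$ witnesses. Selecting it forces $(x_2,x_3,x_4)=(1,0,0)$ and leaves $2$. There are thus $8-2=6$ valid combinations.

\subsection{Station Counting}

For a station budget $\tau$, let $\mathrm{cnt}(\pi)$ be the number of witnesses of $\pi$ in $\Omega_\rho$ with weight at most $\tau$. By Lemma~\ref{lem:expand} and Fact~\ref{fact:count}, it can be computed in time $2^{o(s)}$. To apply Fact~\ref{fact:count}, keep the frozen variables as unit clauses, so that the formula has $\Theta(s)$ variables.

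\begin{algorithm}[h]
\caption{Counting the solutions in one cube}
\label{alg:cube}
\begin{algorithmic}
\State \textbf{Input}: $F$, $B$, $\rho$, $\tau$
\State Traverse the tree of runs depth first, computing $\mathrm{cnt}(\pi)$
\State Skip the descendants of every run with $\mathrm{cnt}(\pi)=0$
\State Stop and \textbf{return} \textsc{hard} as soon as more than $M$ runs with positive count have been seen
\State \textbf{return} $\sum(-1)^{|\pi|}\mathrm{cnt}(\pi)$ over the visited runs
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:cube} computes at most $1+mM$ counts, so it takes time $2^{o(s)}$. By part 3) of Lemma~\ref{lem:expand}, the skipped runs have count zero. By part 1), any number it returns is the exact number of solutions of weight at most $\tau$ in the cube. Call $\rho$ \emph{hard} if the algorithm returns \textsc{hard}.

\subsection{Searching over the Cubes}
\label{sec:search}

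Two searches act on the $N-s$ qubits that hold $\rho$.

\emph{Search I} starts from the uniform superposition. It marks $\rho$ if Algorithm~\ref{alg:cube} returns a positive number, and it applies Fact~\ref{fact:aa} with $\alpha=2^{-(N-s)}$.

\emph{Search II} uses a different starting circuit $\mathcal A$. This circuit prepares the uniform superposition and performs $2^s$ Grover iterations that mark the hard $\rho$. The outer search marks $\rho$ if direct evaluation of all $2^s$ points of $\Omega_\rho$ finds a solution within the budget. It applies Fact~\ref{fact:aa} with $\alpha=2^{2s-(N-s)}$.

Algorithm~\ref{alg:main} combines these steps.

\begin{algorithm}[h]
\caption{Block search for the CSLP}
\label{alg:main}
\begin{algorithmic}
\For{each budget $0,1,\dots,n$}
\For{each leaf $F$ of Section~\ref{sec:short}, twice}
\State $\tau\gets$ budget minus the ones fixed at this leaf
\If{$F$ has fewer than $n/2$ variables}
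\State Run Grover search on all its variables
\Else
\State Choose a block $B$ uniformly at random
\State Run Searches I and II
\State Enumerate the cubes that they return
\EndIf
\State If a verified solution is in budget, \textbf{return} it
\EndFor
\EndFor
\State \textbf{return} \textsc{infeasible}
\end{algorithmic}
\end{algorithm}

\section{Analysis and Results}

\begin{theorem}
\label{thm:main}
Fix $0<\varepsilon<1/4$ and $c\ge1$. Consider CNF formulas of any width that satisfy~\eqref{eq:delta}, and let
\[
\sigma=n(\log n)^{1/4-\varepsilon}/\Delta .
\]
\begin{enumerate}
\item Algorithm~\ref{alg:main} runs in time $O(2^{n/2-\sigma})$. It never returns an invalid assignment. If the formula is satisfiable, it returns a solution of minimum weight with probability at least $3/4$.
\item A classical randomized algorithm that never errs counts the solutions of each weight in expected time $O(2^{n-\sigma})$.
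\end{enumerate}
\end{theorem}

The proof shows that hard cubes are rare. Lemma~\ref{lem:few} bounds the number of witnessed runs that freeze few variables. Lemma~\ref{lem:rare} shows that almost every cube has no other witnessed runs.

\subsection{Levels}

Fix a block and a run. If $v$ is frozen at slot $(a,j)$, define its \emph{level} $\ell(v)=a$ and its index $\iota(v)=j$. If $v\in B$ is never frozen, put $\ell(v)=r+1$ and $\iota(v)=\infty$. For $0\le j\le m$, define
\[
\lambda_j(v)=
\begin{cases}
\ell(v),&v\in B,\ \iota(v)\le j,\\
\ell(v)-1,&v\in B,\ \iota(v)>j,\\
0,&v\notin B.
\end{cases}
\]
This is nondecreasing in $j$. Each round visits the indices in decreasing order, so the free set just before slot $(a,j)$ is
\begin{equation}
U_{a,j}=\{v:\lambda_j(v)\ge a\}.
\label{eq:U}
\end{equation}
If $C_j$ is retired in round $d$, then
\begin{gather}
|V_j\cap U_{d,j}|>t_d,\label{eq:wide}\\
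|V_j\cap U_{a,j}|\le t_a\quad(1\le a<d),\label{eq:before}\\
|\{v\in V_j\cap B:\ell(v)=d\}|\le t_{d-1}.\label{eq:pool}
\end{gather}
The first two statements are the retirement rule. For $d=1$, the third is $|V_j|\le k$. For $d>1$ it follows from~\eqref{eq:before}, because all variables of level $d$ lie in $U_{d-1,j}$.

\subsection{Runs That Freeze Few Variables}

We use the usual bound that, for real $0<u\le b$, at most $(eb/u)^u$ binary strings of length $b$ have at most $u$ ones.

\begin{lemma}
\label{lem:few}
For every $B$ and $\rho$, at most $M$ runs have a witness in $\Omega_\rho$ and freeze at most $\beta s$ variables.
\end{lemma}

\begin{proof}
Let $\pi$ have a witness $z\in\Omega_\rho$, and write $W=W(\pi)$. We recover $\pi$ from $W$, the levels on $W$, the values of $z$ on $W$, and $2|W|$ further bits.

Suppose that the rounds before $a$ have been recovered, so the clauses active at the start of round $a$ are known. Let $j_1<j_2<\cdots$ be the indices selected in round $a$, and put
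\[
U^{(0)}=\{v\in B:\ell(v)>a\},\qquad U^{(i)}=U^{(i-1)}\cup Y_{j_i}.
\]
We claim that $j_i$ is the least $j$ such that $C_j$ is active at the start of round $a$, $V_j\cap U^{(i-1)}=\varnothing$, and $C_j(z)=0$.

The index $j_i$ has these properties, since $U^{(i-1)}$ is the free set just after its selection. Suppose that some $j<j_i$ had them. Then $U_{a,j}\subseteq U^{(i-1)}$, so $C_j$ has no free variable at slot $(a,j)$ or later. It therefore survives. This contradicts $C_j(z)=0$ and proves the claim.

The three properties can be tested from the recorded data once $U^{(i-1)}$ is known. Indeed, $U^{(i-1)}\supseteq B\setminus W$, so $z$ is known on every $V_j$ that avoids $U^{(i-1)}$.

Given $j_i$, describe $Y_{j_i}$ by one bit for each variable of level $a$ in $V_{j_i}$. By~\eqref{eq:pool} and~\eqref{eq:wide}, this takes at most $t_{a-1}=2t_a<2|Y_{j_i}|$ bits, and it determines $U^{(i)}$. The round is complete when every variable of level $a$ has been accounted for.

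The sets $Y_j$ partition $W$, so $2|W|$ bits suffice in total. The number of runs is at most
\[
\sum_{i\le\beta s}\binom si(r\cdot2\cdot4)^i\le(8er/\beta)^{\beta s}=M.\qedhere
\]
\end{proof}

\subsection{Runs That Freeze Many Variables}

\begin{lemma}
\label{lem:rare}
Choose $B$ and $\rho$ uniformly at random. The probability that some run has a witness in $\Omega_\rho$ and freezes more than $\beta s$ variables is at most $2p\,2^{-3s}$.
\end{lemma}

\begin{proof}
Call $B$ \emph{heavy for} $z$ if some run for $B$ has witness $z$ and freezes more than $\beta s$ variables. We prove that, for every fixed $z$,
\begin{equation}
\Pr_B[B\text{ is heavy for }z]\le2p\,2^{-4s}.
\label{eq:heavy}
\end{equation}
This implies the lemma. Choose $B$ and $z$ independently and uniformly, and let $\rho$ be the part of $z$ outside $B$. Conditional on the event in the lemma, $B$ is heavy for $z$ with probability at least $2^{-s}$.

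To prove~\eqref{eq:heavy}, we give each heavy block a short description. The clauses that $z$ falsifies will point to many members of the block. Fix $z$, a heavy block $B$, and a run that shows it is heavy.

\smallskip
\emph{Step 1: choosing a phase.} Divide the rounds into $p$ phases, where phase $i$ consists of rounds $(i-1)h+1,\dots,ih$. Put $b_i=(4p)^is/h$. Since $\sum_{i=1}^pb_i\le\beta s$, there is a first phase $i$ that freezes more than $b_i$ variables. Let $Z$ be the set frozen in that phase, $P$ the set frozen in earlier phases, and $L=B\setminus(P\cup Z)$. Then
\begin{equation}
|Z|>\frac{4s}{h},\qquad|P|\le\frac{b_i}{4p-1}\le\frac{|Z|}{2p}.
\label{eq:phase}
\end{equation}
Write $t=t_{ih}$ for the last threshold of the phase. Thus $t\ge w$ and $t_{(i-1)h}=Kt$.

\smallskip
\emph{Step 2: a scan of the clauses.} The scan visits $j=1,\dots,m$, which reverses the order used in each round. It maintains a set of \emph{known} variables and an estimate $\mu(v)$ for every variable. Initially the known variables are those of $P$, with $\mu(v)=\ell(v)-1$. Every unknown variable has $\mu(v)=0$.

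The scan \emph{probes} $C_j$ if all of the following hold:
\begin{enumerate}
\item[(a)] $C_j(z)=0$;
\item[(b)] $V_j\cap L=\varnothing$;
\item[(c)] $|\{v\in V_j:\mu(v)\ge a\}|\le t_a-t/2$ for $1\le a\le ih$.
\end{enumerate}
By (a), a probed clause does not survive, so it is retired in some round $d$. By (b) and~\eqref{eq:wide}, $d\le ih$. Define
\[
I_j=\{v\in V_j:\lambda_j(v)\ge d>\mu(v)\}\subseteq P\cup Z.
\]
By~\eqref{eq:U}, \eqref{eq:wide}, and (c),
\begin{equation}
|I_j|>t/2.
\label{eq:progress}
\end{equation}
For each $v\in I_j$, the scan sets $\mu(v)=\lambda_j(v)$ and declares $v$ known. Clauses that are not probed cause no change.

Since $\lambda_j$ is nondecreasing in $j$, we have $\mu\le\lambda_{j-1}$ just before step $j$. Every known variable has $\mu(v)\in\{\ell(v)-1,\ell(v)\}$.

A member of $I_j$ is \emph{discovered} if it was unknown before the probe, and \emph{promoted} otherwise. A promoted variable has $\ell(v)=d$, and its estimate rises from $d-1$ to $d$. Hence each variable is discovered at most once and promoted at most once. Let $X\subseteq Z$ be the set of all discovered variables, and let $y=|X|$.

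\smallskip
\emph{Step 3: at least half of $Z$ is discovered.} The set $Z$ is the disjoint union of the sets $Y_j$ selected in phase $i$. Consider one of them, selected in round $d$. It has more than $t_d\ge t$ members. If fewer than $t/2$ of them are unknown just before step $j$, then at least half have already been discovered.

Suppose instead that at least $t/2$ are unknown. We check that $C_j$ is probed. Condition (a) holds because $z$ is a witness. Condition (b) holds because $L\subseteq U_{d,j}$ and $V_j\cap U_{d,j}=Y_j\subseteq Z$.

For (c), first let $a<d$. Every $v\in V_j$ with $\mu(v)\ge a$ lies in $V_j\cap U_{a,j}$. By~\eqref{eq:before}, this set has at most $t_a$ members. It contains $Y_j$, and so it contains at least $t/2$ variables with estimate zero. This gives (c) for $a$.

Now let $d\le a\le ih$, and suppose that $v\in V_j$ has $\mu(v)\ge a$. Then $\lambda_{j-1}(v)\ge d$, so $v\in V_j\cap U_{d,j}=Y_j$. But members of $Y_j$ have $\lambda_{j-1}(v)=d-1$, a contradiction. The count in (c) is therefore zero, and $t_a-t/2>0$.

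So $C_j$ is probed, and all of $Y_j$ is known afterwards. It follows that $y\ge|Z|/2$, and~\eqref{eq:phase} gives
\begin{equation}
y>2s/h,\qquad|P|\le y/p.
\label{eq:y}
\end{equation}
There are at most $2y+|P|\le3y$ discoveries and promotions in total. By~\eqref{eq:progress}, the number $g$ of probes satisfies
\begin{equation}
g\le6y/t\le y.
\label{eq:g}
\end{equation}

\smallskip
\emph{Step 4: describing $B$.} Record $i$, $y$, and the following data. Lists and strings are padded to the stated lengths.
\begin{enumerate}
\item The set $B\setminus X$, with each member marked as lying in $L$, in $P$, or in neither. There are at most $\binom N{s-y}3^s$ choices.
\item The levels on $P$, and the round $d$ of each probe. Each list has length $y$, giving at most $r^{2y}$ choices.
\item For each probe, one bit per variable of $V_j$, telling whether it is discovered there. By~\eqref{eq:g}, $gk\le6yK^p$. The concatenation has length $6yK^p$ and exactly $y$ ones, giving at most $(6eK^p)^y$ choices.
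\item The level and the new estimate of each discovered variable. There are at most $(2r)^y$ choices.
\item For each probe with $d$ in phase $i$, one bit per previously known variable of level $d$ in $V_j$, telling whether it is promoted. By~\eqref{eq:pool}, a probe needs at most $t_{d-1}\le Kt$ bits. The promoted variables lie in $X$. The concatenation has length $6yK$ and at most $y$ ones, giving at most $(6eK)^y$ choices.
\item For each probe with $d$ in an earlier phase, one bit per variable of $V_j$, telling whether it is promoted. The promoted variables lie in $P$. By~\eqref{eq:y}, the concatenation has length $6yK^p$ and at most $y/p$ ones. This gives at most $(6epK^p)^{y/p}\le(6epK)^y$ choices.
\end{enumerate}

Together with $F$ and $z$, these data determine $B$. Items 1 and 2 give $L$ and the initial state of the scan. From the current state one can test (a)--(c). At a probe, items 2--6 give the update of the state, including the levels of the newly known variables. Replaying the scan therefore produces $X$, and item 1 supplies the rest of $B$.

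\smallskip
\emph{Step 5: counting descriptions.} We have
\[
\binom N{s-y}\Big/\binom Ns\le\Bigl(\frac{s}{N-s}\Bigr)^y\le(2K^{-p-6})^y.
\]
Items 2--6 contribute at most $(2(6e)^3pr^3K^{p+2})^y$ choices. For given $i$ and $y$, the fraction of blocks described is thus at most
\[
3^s\bigl(4(6e)^3pr^3K^{-4}\bigr)^y\le3^sK^{-3y},
\]
by~\eqref{eq:large} and $4(6e)^3<2^{15}$. Sum over the $p$ phases and over $y>2s/h$, and recall that $K=2^h$. The result is at most
\[
2p\,3^s\,2^{-6s}\le2p\,2^{-4s},
\]
which proves~\eqref{eq:heavy}.
\end{proof}

Lemmas~\ref{lem:expand}--\ref{lem:rare} together form the switching lemma announced earlier. With probability at least $1-2p\,2^{-3s}$, the restriction of $F$ to $\Omega_\rho$ is a signed sum of at most $M=2^{o(s)}$ formulas of width at most $w$. In particular, for every budget,
\begin{equation}
\Pr_{B,\rho}[\rho\text{ is hard}]\le2p\,2^{-3s}.
\label{eq:hardprob}
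\end{equation}

\subsection{Running Time and Success Probability}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Quantum time.} Consider a leaf with $N\ge n/2$ variables. Search I makes $O(2^{(N-s)/2})$ calls to circuits of size $2^{o(s)}$. Search II makes $O(2^{(N-s)/2-s})$ calls to circuits of size $2^{s+o(s)}$. Since $N\ge3s$, the leaf costs $2^{(N-s)/2+o(s)}$, including the final enumeration.

By Lemma~\ref{lem:leaves}, all such leaves together cost at most
\[
\sum_{i\ge0}2^{ik/4+(n-ik-s)/2+o(s)}=2^{(n-s)/2+o(s)}.
\]
The other leaves have $ik>n/2$, and they cost at most
\[
\sum_{ik>n/2}2^{ik/4+(n-ik)/2+o(s)}\le2^{3n/8+o(n)}.
\]
The loop over budgets adds a factor $n+1$. By~\eqref{eq:s} and $8\eta<\varepsilon$, we have $\sigma=o(s)$. The total is therefore $O(2^{n/2-\sigma})$.

\smallskip
\emph{Success probability.} Outputs are verified, so nothing is returned at a budget below the optimum. At the optimal budget, consider a leaf that contains an optimal solution. If it has fewer than $n/2$ variables, Grover search succeeds with probability at least $2/3$.

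Otherwise, by~\eqref{eq:hardprob} and Markov's inequality, the fraction of hard $\rho$ is at most $2^{-2s}/16$ with probability at least $1-32p\,2^{-s}\ge3/4$ over $B$. Fix such a block, and let $\Omega_{\rho^*}$ contain the solution. If $\rho^*$ is not hard, Search I succeeds with probability at least $2/3$.

If $\rho^*$ is hard, write the hard fraction as $\sin^2\theta$. Then $0<\theta\le\pi2^{-s}/8$, so $(2^{s+1}+1)\theta\le\pi/2$. By Fact~\ref{fact:aa}, the iterations in $\mathcal A$ multiply the amplitude of $\rho^*$ by
\[
\frac{\sin((2^{s+1}+1)\theta)}{\sin\theta}\ge\frac2\pi(2^{s+1}+1)\ge2^s.
\]
Thus $\mathcal A$ outputs $\rho^*$ with probability at least $2^{2s-(N-s)}$, and Search II succeeds with probability at least $2/3$.

One attempt on the leaf succeeds with probability at least $\frac34\cdot\frac23=\frac12$. Two independent attempts give $3/4$.

\smallskip
\emph{The classical algorithm.} For each budget and each leaf with $N\ge n/2$, choose a random block and run Algorithm~\ref{alg:cube} on every $\rho$. Enumerate the hard cubes directly. The count is always exact. By~\eqref{eq:hardprob}, the expected cost of the leaf is
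\[
2^{N-s+o(s)}\bigl(1+2p\,2^{-3s}2^s\bigr)=2^{N-s+o(s)}.
\]
Enumerate the other leaves directly. By Lemma~\ref{lem:leaves}, the total is $2^{n-s+o(s)}+2^{5n/8+o(n)}=O(2^{n-\sigma})$. The leaves partition the solutions, so their counts add. Differences between consecutive budgets give the count for each weight.
\end{proof}

\begin{corollary}
For every fixed $\varepsilon>0$, CSLP instances of size polynomial in $n$ can be solved with bounded error in the quantum time~\eqref{eq:headline}. The same holds for Hitting Set and CNF satisfiability with polynomially many sets or clauses. The solutions of a CNF formula of polynomial size can be counted classically, without error, in expected time $O(2^{n-n/(\log n)^{3/4+\varepsilon}})$.
\end{corollary}

\begin{proof}
It suffices to treat $\varepsilon<1/4$. Apply Theorem~\ref{thm:main} with $c=2$, $\Delta=\Theta(\log n)$, and $\varepsilon/2$ in place of $\varepsilon$.
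\end{proof}

More generally, for a CSLP instance one may take $\Delta=\log(2|\mathcal Q|)$ whenever this lies in the range~\eqref{eq:delta}. Throughout that range, Theorem~\ref{thm:main} multiplies the saving $n/\Delta$ obtained from~\cite{cip,fomin,senge} by $(\log n)^{1/4-\varepsilon}$.

\section{Conclusion and Future Work}

This paper lowers the worst-case cost of exact charging station placement on arbitrary networks. Each call in the quantum search settles a whole cube of station combinations. For polynomially many trips, this raises the saving in the exponent from order $n/\log n$ to $n/(\log n)^{3/4+\varepsilon}$. The same gain holds for general CNF formulas, on quantum and on classical computers.

The result is asymptotic, and no experiments are reported. Its constants, and those of the counting algorithm, rule out a benefit at realistic network sizes. The time bound depends on Fact~\ref{fact:count}, which comes from recent preprints; the switching lemma does not. The reversible simulation used here may need $2^{o(s)}$ qubits, whereas the circuit of~\cite{radvand} needs only polynomially many. If the counter runs in polynomial space, Bennett's trade-off~\cite{bennett} restores a polynomial number of qubits within the same time bound.

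The exponent $3/4$ comes only from the width allowed in Fact~\ref{fact:count}. If that fact extends to width $(\log n)^\gamma$ for some $1/4<\gamma<1$, the same proof gives the saving $n/(\log n)^{1-\gamma+\varepsilon}$. Whether the base $\sqrt2$ can be lowered for all instances remains open.

\appendices

\section{Model and Algorithm Parameters}
\label{app:notation}

\begin{center}
\small
\begin{tabularx}{\columnwidth}{lX}
\toprule
Symbol & Meaning\\
\midrule
$n,\mathcal Q,R$ & Number of sites, set of trips, driving range\\
$m,\Delta$ & Number of clauses, and a bound on $\log(m/n)$\\
$F,N$ & A leaf formula and its number of variables\\
$k,w$ & Clause width before and after the expansion\\
$B,s$ & Block and its size\\
$\rho,\Omega_\rho$ & Assignment outside the block, and its cube\\
$p,h,r$ & Phases, rounds per phase, total rounds\\
$t_a,K$ & Threshold in round $a$, and $2^h$\\
$\pi,W(\pi)$ & A run and its frozen variables\\
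$\beta s,M$ & Bounds on frozen variables and on nonzero terms\\
$\tau$ & Station budget\\
\bottomrule
\end{tabularx}
\end{center}

\section{Proof of the Bound on the Number of Leaves}
\label{app:leaves}

\begin{proof}[Proof of Lemma~\ref{lem:leaves}]
Here $m$ is the number of input clauses. A left branch reduces the number of clauses wider than $k$, and a right branch does not increase it. So a path has at most $m$ left branches. A leaf with $i$ right branches is determined by the number of left branches preceding each of them. This is a nondecreasing sequence in $\{0,\dots,m\}^i$, so there are at most $\binom{m+i}{i}$ such leaves.

Put $u=2^{-k/4}\le1/2$. From $\sum_i\binom{m+i}{i}u^i=(1-u)^{-m-1}$ we obtain
\[
\binom{m+i}{i}\le2^{ik/4}e^{2(m+1)u}.
\]
Since $k\ge8\Delta$, we have $(m+1)u\le2n2^{-\Delta}$. This is $o(s)$, because $\Delta\ge(\log n)^{1/4}$ and $s\ge n/(\log n)^{O(1)}$.
\end{proof}

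\end{document}
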